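\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MS}{\mathcal{MS}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eps}{\varepsilon}

\title{Volumes of moduli spaces of surfaces with spherical metric and conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Conical singularities, Constant positive curvature, Goldman form, Earthquakes, Weil--Petersson volumes}

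\begin{document}

\begin{abstract}
We compute the symplectic volume of the moduli space of spherical surfaces of any genus with any number of conical singularities. The angles can be arbitrarily large and only have to avoid an explicit locally finite family of hyperplanes. The volume is a finite sum of integrals of Mirzakhani's polynomials, taken at imaginary lengths, over explicit polytopes. The proof turns the angles of the Delaunay decomposition of a spherical surface into an earthquake. This gives a map to a moduli space of hyperbolic surfaces, whose degree we determine at almost every point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g$ with marked points $p_1,\dots,p_n$, where $n\ge1$ and $2g-2+n>0$. A metric of curvature $1$ with a conical singularity of angle $2\pi\theta_j$ at each $p_j$ satisfies
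$$\frac{\mathrm{Area}}{2\pi}=\sum_{j=1}^n\theta_j-(2g-2+n).$$
When the right-hand side is zero or negative, one considers flat or hyperbolic metrics instead. Up to scale, there is exactly one in each conformal class \cite{Tr}. When it is positive, a conformal class may contain no metric or several. The moduli space $\MS_{g,n}(\theta)$ of \emph{spherical surfaces} is then quite different from the moduli space of curves.

Mondello and Panov studied when this space is nonempty and showed that it can have many components \cite{MP1,MP2}. With Eremenko, they described it for tori with one singularity \cite{EMP}. For the map to the moduli space of curves, see \cite{CL} for the degree and \cite{Tn} for finiteness results. Tahar \cite{Ta} cut every spherical surface into standard pieces, and showed that large angles force it to contain wide digons or whole slit spheres.

In hyperbolic geometry, the basic quantitative result is due to Mirzakhani \cite{Mi}. The moduli space of surfaces with geodesic boundaries of lengths $L_j$ has a Weil--Petersson volume $V_{g,n}(L)$ which is a computable polynomial in the $L_j^2$. This was extended to hyperbolic cone angles at most $\pi$ in \cite{TWZ,DN} and less than $2\pi$ in \cite{AMN,ET}. A formula for larger hyperbolic angles is proposed in \cite{Sa}. These works rely on geodesic pants decompositions or on the identification with the moduli space of curves. Neither is available in positive curvature, where we know of no earlier volume formula.

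Our main result (Theorem 1.3) is such a formula, for all $g$ and $n$. Its statement needs two definitions. We set $N=3g-3+n$.

\begin{defn}
A vector $\theta\in\R_{>0}^n$ is \emph{admissible} if no $\theta_j$ is an integer and no sum $\pm\theta_1\pm\dots\pm\theta_n$ lies in $2g-2+n+2\Z_{\ge0}$. The space $\MS_{g,n}(\theta)$ is then an orbifold of dimension $2N$ with Goldman's symplectic form $\omega$ (see Subsection 2.1). Its \emph{volume} is the orbifold integral of $\omega^N/N!$.
\end{defn}

The first condition is the one under which $\omega$ is symplectic. The second is the non-bubbling condition of \cite{MP2}.

A \emph{multicurve} is a possibly empty collection of disjoint, essential, nonperipheral, pairwise nonisotopic simple closed curves. Its dual graph is a \emph{stable graph} $G$ with edge set $E(G)$ and with $n$ labelled legs. A vertex $v$ has a genus $g_v$ and a valence $n_v$, legs included. We set $m_v=2g_v-2+n_v$.

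\begin{defn}
A \emph{configuration} on $G$ consists of a sign $\epsilon_j$ for each leg, an integer $k_v\ge0$ for each vertex, and a set $O$ of half-edges which contains at least one half of each edge. An edge with exactly one half in $O$ is directed away from that half. We require that these edges form no directed cycle.

The configuration is \emph{feasible} for $\alpha\in\R_{>0}^{E(G)}$ if there are real numbers $s_h$, one for each half-edge, such that:
\begin{itemize}
\item[(i)] $s_h\ge\alpha_e$ whenever $h\in O$ is a half of $e$;
\item[(ii)] $s_h+s_{h'}\ge0$ for each edge $\{h,h'\}$;
\item[(iii)] $\sum_{h\text{ at }v}s_h\le\sum_{j\text{ at }v}\epsilon_j\theta_j-m_v-2k_v$ for each vertex $v$.
\end{itemize}
We define the integer
$$D_G(\theta,\alpha)=\sum_{\text{feasible}}(-1)^{|O|}\prod_j\epsilon_j\prod_v(-1)^{g_v}\binom{m_v+k_v-1}{k_v}.$$
\end{defn}

Adding the inequalities (iii) over all vertices bounds the $k_v$. Adding them over the vertices from which a directed path leads to a given $h\in O$ gives $\alpha_e\le\sum_j\theta_j$. Thus $D_G$ is a finite combination of indicator functions of polytopes. We put $\varsigma(\theta)=\prod_j(-1)^{\lfloor\theta_j\rfloor}$.

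\begin{thm}
For every admissible $\theta$, the volume of $\MS_{g,n}(\theta)$ is finite and equal to
$$(-1)^N\varsigma(\theta)\sum_G\frac{(-4\pi^2)^{|E(G)|}}{|\Aut G|}\int_{\R_{>0}^{E(G)}}D_G(\theta,\alpha)\prod_vV_{g_v,n_v}(2\pi i\theta_v,2\pi i\alpha_v)\prod_e\alpha_e\,d\alpha_e .$$
The sum is over stable graphs of type $(g,n)$. The lists $\theta_v$ and $\alpha_v$ collect the variables of the legs and of the half-edges at $v$.
\end{thm}

We use orbifold volumes, so that $V_{0,3}=1$ and $V_{1,1}(L)=(L^2+4\pi^2)/48$. Integrating a polynomial over a polytope whose facets move linearly gives a piecewise polynomial, hence the following consequence.

\begin{cor}
Outside a locally finite family of rational hyperplanes, $\pi^{-2N}\Vol\MS_{g,n}(\theta)$ is locally a polynomial in $\theta$ with rational coefficients and of degree at most $2N$.
\end{cor}

For instance, if $2m$ is the even integer nearest to $\theta$, then
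$$\Vol\MS_{1,1}(\theta)=\frac{\pi^2}{6}\,m\,(\theta-m)\,|\theta-2m|.$$
For the graph without edges, $(-1)^gD_G$ is the Leray--Schauder degree of Chen and Lin \cite{CL}. We do not use their theorem.

The proof of Theorem 1.3 is at the end of Section 4. A spherical surface is obtained from a cusped hyperbolic surface by bending along weighted arcs. Shearing by $t$ times the weights instead gives a map $E_t$ to a moduli space of bordered hyperbolic surfaces. The integral of the pulled-back volume form is a polynomial in $t$ (Section 3), and its value at $t=i$ is the spherical volume up to sign. For $t>0$ it is the integral of the degree of $E_t$. This degree is not constant, but it is a sum over multicurves (Theorem 4.1), which Mirzakhani's method can integrate. Examples are given in Section 5.

Passing from bending to shearing through a complex parameter is the idea of complex earthquakes \cite{EM,Mc} and of Wick rotations \cite{BB}. What is new here is its use for volumes, together with the computation of the degree.

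\section{Basic notions}

We write $\dot\Sigma$ for $\Sigma$ minus its marked points, and likewise for subsurfaces. Throughout, no conical angle is an integer multiple of $2\pi$. Let $\cS(\theta)$ be the space of spherical metrics up to isotopy, so that $\MS_{g,n}(\theta)$ is its quotient by the pure mapping class group. Let $\cT(L)$ be the Teichm\"uller space of hyperbolic metrics with boundary lengths $L$.

\subsection{Monodromy and the Goldman form}

\begin{lem}
The monodromy of a surface in $\cS(\theta)$ is not contained in the group of rotations about an axis.
\end{lem}

\begin{proof}
Otherwise, for a suitable developing map $f$, the form $df/f$ is meromorphic on $\Sigma$. It has a simple pole at each $p_j$, since $\theta_j\notin\Z$. It has no zero, since $f$ is locally injective on $\dot\Sigma$. Hence $2g-2\le-n$, a contradiction.
\end{proof}

The lifts of the monodromy to $SU(2)$ are therefore irreducible. By Luo's theorem \cite{Lu} (see also \cite{MP3}), monodromy identifies $\cS(\theta)$ locally with the $2N$-dimensional manifold of classes of irreducible representations with the given peripheral conjugacy classes. The same holds when $\theta$ varies.

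Let $\varpi$ be Goldman's holomorphic symplectic form on the relative $SL_2(\C)$ character varieties. We normalize it to be the Weil--Petersson form $\sum d\ell\wedge d\tau$ on $\cT(L)$. On $\cS(\theta)$ it is real and nondegenerate \cite{MP3}. We set $\omega=-\varpi$ and orient $\cS(\theta)$ by $\omega^N$.

Consider a multicurve $(c_1,\dots,c_r)$ with complementary components $\Sigma_v$ on which the representation is irreducible. Suppose that the monodromy of $c_a$ is diagonalizable and nontrivial, and let $\ell_a$ be a local branch of its complex length. The Hamiltonian flow of $\ell_a^2/2$ is the twist flow along $c_a$, and its time-one map is the Dehn twist \cite{Go}. If $u_a$ is its time parameter, symplectic reduction gives
\begin{equation}
\frac{\varpi^N}{N!}=\prod_v\frac{\varpi_v^{N_v}}{N_v!}\wedge\prod_a d\Big(\frac{\ell_a^2}{2}\Big)\wedge du_a .
\end{equation}

\subsection{Grafting}

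Let $T$ be an ideal triangulation of $\dot\Sigma$, and $|T|$ its number of edges. Suppose that the two triangles adjacent to an edge $e$ develop to the triples $(a,b,c)$ and $(c,b',a)$ of $\C\mathbb P^1$, with $e=ac$. The cross-ratio of $e$ is
\begin{equation}
X_e=-ww',\qquad w=\frac{b-c}{b-a},\qquad w'=\frac{b'-a}{b'-c}.
\end{equation}
For $z\in\C^{|T|}$, let $\rho(z)$ be the representation with cross-ratios $X_e=e^{z_e}$. Let $L_j(z)$ be the sum of the $z_e$ over the ends of edges at $p_j$. We use two standard facts \cite{Fo,FG}. First, the real vectors with $L_j(z)=L_j\ge0$ are the shear coordinates on $\cT(L)$. Second, on the parallel affine spaces where the $L_j(z)$ are fixed, $\varpi$ is given by one and the same constant $2$-form.

Now let $z=\sigma+i\phi$, with $L_j(\sigma)=0$, $\phi_e\ge0$ and $L_j(\phi)=2\pi\theta_j$. Take the cusped hyperbolic surface $Y$ with shear coordinates $\sigma$, and insert a lune of angle $\phi_e$ along each edge $e$. The result is a projective structure, which we call a \emph{grafted surface}. It depends continuously on $z$ and its monodromy is $\rho(z)$. Near $p_j$, its developing map is the $\theta_j$-th power of a local coordinate.

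Thurston's construction recovers $Y$ and the lunes from the projective structure \cite{KT,KP}; see \cite{GG} for punctured surfaces. Each point $u$ of the universal cover lies in the convex hull of the ideal points of a unique maximal round disc $D(u)$. Among the discs containing $u$, it is the only one whose Poincar\'e metric is minimal at $u$. The convex hulls are the polygons of $Y$ and the arcs that foliate the lunes.

On a spherical surface, the ideal points are conical singularities. The discs $D(u)$ are centered on the Voronoi graph, which is finite \cite[Section 4]{MP2}. Its vertices give the polygons and its edges give the lunes. This yields the following form of Thurston's theorem.

\begin{prop}
The surfaces of $\cS(\theta)$ are exactly the grafted surfaces with angles $2\pi\theta$ whose monodromy is conjugate into $SO(3)$. The triangulation $T$, called a Delaunay triangulation, is unique up to flips of edges with $\phi_e=0$.
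\end{prop}

For an edge $e$ of $T$, let $\lambda_e\in(0,2]$ be the chordal distance between its developed endpoints. These numbers satisfy the triangle inequalities. By (2.2), they are Penner coordinates \cite{Pe} of $Y$. We put $\lambda(x)=\min_e\lambda_e$. This is a continuous function of the surface $x$, because a diagonal of an inscribed polygon is never shorter than all of its sides.

If $\lambda$ is bounded below, then $z$ is bounded. There are finitely many triangulations up to mapping classes. Hence \emph{the surfaces with $\lambda\ge c>0$ form a compact set modulo the mapping class group}, and this remains true when $\theta$ varies in a compact set.

\subsection{Earthquakes}

\begin{defn}
For a grafted surface $x$ and $t\in\C$, we set $E_t(x)=\rho(\sigma+t\phi)$.
\end{defn}

Flipping an edge with $\phi_e=0$ changes $\sigma$ by the usual formulas and does not change the other weights. So $E_t$ does not depend on the choice of $T$. The representation $E_i(x)$ is the monodromy of $x$. For $t>0$ we obtain an equivariant map
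$$E_t:\cS(\theta)\to\cT(2\pi t\theta).$$

\begin{defn}
Let $\Sigma_v$ be a component of the complement of a multicurve, with its new ends regarded as punctures. Grafted surfaces $x_\nu$ on $\Sigma$ \emph{converge} to a grafted surface $P$ on $\Sigma_v$ if the following holds. An exhaustion of $P$ by compact subsurfaces embeds in the $x_\nu$, compatibly with the markings, so that suitably normalized developing maps converge smoothly on compact subsets of $\widetilde P$.
\end{defn}

\begin{lem}
If $x_\nu$ converges to $P$, then the restriction of $E_t(x_\nu)$ to $\pi_1(P)$ converges to $E_t(P)$. In particular, $E_t$ is continuous.
\end{lem}

\begin{proof}
We first show that $D_\nu(u_\nu)\to D(u)$ when $u_\nu\to u\in\widetilde P$. Relatively compact discs of $D(u)$ are eventually approximated by discs of $x_\nu$. So any limit $D$ of the developed discs $D_\nu(u_\nu)$ has a Poincar\'e metric at $u$ at most that of $D(u)$. (This metric is zero if $D$ is a plane.) It suffices to prove that $D$ lifts to $\widetilde P$.

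If it does not, a disc growing from $u$ meets an ideal point in the interior of $D$. Near that point, $\widetilde P$ contains a small compact annular sector of angle $3\pi$. For large $\nu$ this sector lies in $D_\nu(u_\nu)$, although the developing map is not injective on it. This contradiction proves the claim. Moreover, ideal points of $D_\nu(u_\nu)$ accumulate only at ideal points of $D(u)$, because the developing map extends across the rest of the boundary.

Now represent $\gamma\in\pi_1(P)$ by a path that starts in a polygon and crosses lunes with axes $l_1,\dots,l_q$ and angles $\phi_1,\dots,\phi_q$. Let $R_l(\zeta)$ be the translation of complex length $\zeta$ along $l$. The bending formula \cite{EM} reads
$$E_t(\gamma)=R_{l_1}\big((t-i)\phi_1\big)\cdots R_{l_q}\big((t-i)\phi_q\big)\,E_i(\gamma).$$
By the first part, each lune of $x_\nu$ met by this path has its axis close to some $l_a$ or to a diagonal of a polygon of $P$. Across a lune, the disc $D_\nu$ turns about the axis by the angle of the lune, always in the same direction. The discs converge uniformly along the path. Hence the angles of the lunes near $l_a$ add up to $\phi_a+o(1)$, and those near a diagonal add up to $o(1)$. The products therefore converge.
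\end{proof}

The set $C_T\subset\cS(\theta)$ of surfaces with Delaunay triangulation $T$ is semianalytic, and $\sigma,\phi$ are analytic on it. By continuity of $E_1$ and the compactness above, the sets $C_T$ form a locally finite cover. On each of them, $E_t^*\varpi^N$ is a polynomial in $t$ of degree at most $2N$, whose coefficients are differential forms.

\subsection{Cutting and gluing}

A \emph{round curve} in a spherical surface is a simple closed curve that develops to a circle and whose monodromy is a nontrivial rotation. It turns by a total angle $2\pi\alpha$ about the axis of this rotation.

\begin{lem}
In the annular cover of their homotopy class, two distinct homotopic round curves bound a band foliated by parallels.
\end{lem}

\begin{proof}
On this cover, choose a developing map $f$ such that $|f|$ is single-valued. Both curves are components of level sets of $|f|$. The form $df/f$ has no zero, so they are disjoint and bound an annulus. By the Poincar\'e--Hopf formula, $df/f$ has no pole in this annulus.
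\end{proof}

Suppose that a multicurve $(c_1,\dots,c_r)$ is represented by disjoint round curves. Cut along them, and cap the two sides of $c_a$ with conical discs of angle $2\pi\alpha_a$ and of complementary radii $\varrho$ and $\pi-\varrho$. We get a spherical structure $x'$ on the cut surface. By Lemma 2.6, it does not depend on the representatives.

Conversely, suppose that $x'$ has equal angles at the two points created by each $c_a$. Suppose also that these points are the centers of disjoint conical discs whose two radii add up to more than $\pi$. We can then remove discs of complementary radii and glue their boundaries. The resulting surfaces are parametrized injectively by twists $u\in\R^r$, and integer translations act as Dehn twists. They form an open subset of $\cS(\theta)$, on which (2.1) holds with $\ell_a=2\pi i\alpha_a$.

\section{Degenerations}

We fix $t>0$ and write $E=E_t$. For $Z\in\cT(2\pi t\theta)$ and a curve $c$, we set $\alpha_c(Z)=\ell_c(Z)/2\pi t$. If $c$ surrounds $p_j$, then $\alpha_c=\theta_j$.

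\subsection{Clusters and walls}

\begin{defn}
A \emph{cluster} is an isotopy class of compact connected subsurfaces $S\subset\Sigma$ with the following properties: $S$ contains a marked point, $\partial S$ contains none, $\chi(\dot S)<0$, and no boundary curve bounds a disc without marked points. The cluster is \emph{principal} if all its boundary curves are peripheral. For an integer $k\ge0$, we define the \emph{wall function}
$$A_{S,k}(Z)=\sum_{p_j\in S}\theta_j-\sum_{c\subset\partial S}\alpha_c(Z)+\chi(\dot S)-2k .$$
Its zero set is a \emph{wall}.
\end{defn}

Two boundary curves of $S$ may be isotopic, and then both are counted. On a wall, the length of $\partial S$ is at most $2\pi t\sum\theta_j$, so the walls are locally finite. A vector $\theta$ without integer entries is admissible exactly when no principal wall function vanishes.

\begin{lem}
Let $x\in C_T$. Suppose that no $\lambda_e$ lies in $(\eta,\eta')$, where $\eta'\le1$ and $\eps=\eta/\eta'$ is small enough. Call an edge short if $\lambda_e\le\eta$, and long otherwise. Let $K$ be a component of the complex formed by the short edges and by the triangles with three short sides. Then a regular neighborhood $S$ of $K$ is a cluster, and for some integer $k\ge0$ we have:
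\begin{itemize}
\item[(i)] $\sum_{e\subset K}(\sigma_e+i\phi_e)=i\pi\,(2k-\chi(\dot S))+O(\eps)$;
\item[(ii)] $2\pi\alpha_c(E(x))=\phi(c)+O(\eps^{1/4})$ for each $c\subset\partial S$, where $\phi(c)$ is the total weight crossed by $c$;
\item[(iii)] $A_{S,k}(E(x))=O(\eps^{1/4})$.
\end{itemize}
The constants depend only on $g$, $n$, $t$ and an upper bound for $\theta$.
\end{lem}

\begin{proof}
By the triangle inequality, all diagonals of a polygon with short sides are short. So no triangle has exactly two short sides, and no component of $\Sigma\setminus S$ is a disc without marked points. If $K$ has $e_K$ edges and $f_K$ triangles, then $\chi(\dot S)=f_K-e_K<0$. Thus $S$ is a cluster.

(i) For an edge $e\subset K$, compute the factors $w,w'$ of (2.2) in a stereographic coordinate centered at one of its endpoints. Moving the center by $O(\eta)$ multiplies them by $1+O(\eta^2)$. A triangle whose only short side is $e$ contributes a factor $1+O(\eps)$. For a triangle of $K$, computed in a single coordinate, the three factors have product $-1$. The absolute values of their arguments are the angles of a Euclidean triangle, so they add up to $\pi$. Hence
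$$\prod_{e\subset K}X_e=(-1)^{e_K+f_K}(1+O(\eps)).$$
This gives (i) with $k\in\Z$. Since $\phi_e\ge0$ and $\phi_e\equiv\pi+\arg w+\arg w'$ modulo $2\pi$, we have $\phi_e\ge\pi-|\arg w|-|\arg w'|$. Summing gives $\sum\phi_e\ge\pi(e_K-f_K)-O(\eps)$, so $k\ge0$.

(ii) The curve $c$ crosses only long edges, each time near an end in $K$. Represent the decorated cusps of $Y$ by vectors of $\R^2$ whose determinants are the $\pm\lambda_e$. To a crossing of $e$ attach the basis $(v_1,v_2/\lambda_e)$, where $v_1$ is the nearby end and $v_2$ is the other one. Let $e,e'$ be consecutive crossed edges and let $f$ be the third side of their triangle.

If $c$ turns about $v_1$, the change of basis is unipotent and upper triangular, with entry $\pm\lambda_f/\lambda_e\lambda_{e'}=O(1/\eta')$. Otherwise $c$ runs along the short edge $f$. The change of basis is then lower triangular, with diagonal entries $(\lambda_{e'}/\lambda_e)^{\pm1}=1+O(\eps)$ and off-diagonal entry $\pm\lambda_f=O(\eta)$. After one diagonal conjugation, all these matrices are $\mathrm{Id}+O(\sqrt\eps)$.

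Replacing $\sigma$ by $\sigma+t\phi$ inserts $\mathrm{diag}(e^{t\phi_e/2},e^{-t\phi_e/2})$ at each crossing. The order of the two entries is always the same, because $K$ stays on one side of $c$. The trace of $c$ is therefore $2\cosh(t\phi(c)/2)+O(\sqrt\eps)$, which proves (ii).

(iii) Combine (i) and (ii) with the identity
$$\sum_{c\subset\partial S}\phi(c)=2\pi\sum_{p_j\in S}\theta_j-2\sum_{e\subset K}\phi_e .\qedhere$$
\end{proof}

\begin{cor}
Let $x_\nu$ be spherical surfaces whose angles converge, and suppose that $E(x_\nu)\to Z$. Either $x_\nu$ has a convergent subsequence, or $\lambda(x_\nu)\to0$ and $Z$ lies on a wall.
\end{cor}

\begin{proof}
If $\lambda(x_\nu)$ does not tend to $0$, a subsequence converges modulo mapping classes. Since these act properly on Teichm\"uller space, a further subsequence converges. If $\lambda(x_\nu)\to0$, the $\lambda_e$ have a gap with $\eps\to0$. The clusters given by Lemma 3.2 have bounded boundary length on $Z$. So one pair $(S,k)$ occurs infinitely often, and $A_{S,k}(Z)=0$.
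\end{proof}

\subsection{Simple degenerations}

Given a cluster $S$, let $\gamma$ be the multicurve formed by its nonperipheral boundary curves. We denote by $\Sigma_v$ the components of the cut surface, and by $\Sigma_0$ the one that contains $S$.

\begin{lem}
In Corollary 3.3, suppose that $\lambda(x_\nu)\to0$, that $A_{S,k}$ is the only wall function vanishing at $Z$, and that $\alpha_c(Z)\notin\Z$ for all $c\subset\partial S$. Then a subsequence of $x_\nu$ converges on each $\Sigma_v$ to a grafted surface $P_v$, with angle $2\pi\alpha_c(Z)$ at the punctures created by $c$.

On $\Sigma_0$, the normalized developing maps are stereographic coordinates multiplied by factors tending to infinity. The punctures of $P_0$ that lie outside $S$ develop to $\infty$.
\end{lem}

\begin{proof}
After applying mapping classes and extracting, we can assume that $T$ is fixed, that $\phi$ and the $\lambda_e$ converge, and that all ratios of the $\lambda_e$ converge in $[0,\infty]$. Put $\eta=\lambda(x_\nu)$. Let $K$ be a component of the complex of Lemma 3.2 for the edges of order $\eta$. Its neighborhood corresponds to $S$.

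Suppose that $\lambda_e\to0$ for an edge $e\not\subset K$. The gap just above $\lambda_e$ gives a component containing $e$, whose neighborhood must again correspond to $S$. Then $e$ is homotopic to a path of edges of $K$. So $\lambda_e=O(\eta)$ and $e\subset K$, a contradiction. Hence all edges outside $K$ are of order $1$.

Call a triangle small, thin or large if it has three, one or no short sides. The two long sides of a thin triangle have ratio tending to $1$. In the surface $Y_\nu$, a corner between $e$ and $e'$, opposite to $f$, has horocyclic length $\lambda_f/\lambda_e\lambda_{e'}$.

For $v\ne0$, fix the position in $\mathbb H^2$ of a large triangle of $\Sigma_v$. Corners of large triangles are of order $1$, while the corner between the long sides of a thin triangle is $O(\eta)$. So the thin triangles collapse to geodesics, and the large ones converge to an ideal triangulation of a cusped surface $Y_v$.

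For $v=0$, fix the position of a triangle with a short side. Corners adjacent to a short side are of order $1/\eta$, while corners between two long sides are $O(1)$. When we leave a thin triangle through a long side and turn about the end of its short side, we only cross corners of the second kind until we reach the next thin triangle. These corners collapse. So the small and thin triangles converge to an ideal triangulation of a cusped surface $Y_0$. The apexes of the thin triangles are the punctures outside $S$.

In both cases, each edge of $Y_v$ is the limit of a finite chain of edges of $T$. Give it the sum of their limiting weights, and let $P_v$ be the resulting grafted surface. Then $x_\nu$ converges to $P_v$. The angle at a new puncture is $\lim\phi(c)$, which is given by Lemma 3.2(ii).

On $\Sigma_0$, the developing maps are normalized by the three vertices of our triangle. This is achieved by a stereographic coordinate centered at an end of its short side and divided by $\eta$. The apexes of thin triangles then tend to $\infty$.

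Finally, $E(x_\nu)$ converges. By Lemma 2.5, the mapping classes used at the beginning have only finitely many restrictions to the $\Sigma_v$. So they can be removed after a last extraction.
\end{proof}

\subsection{Finiteness}

\begin{prop}
If $\theta$ is admissible and $t>0$, then $E_t^*\varpi^N$ is absolutely integrable on $\MS_{g,n}(\theta)$.
\end{prop}

\begin{proof}
It suffices to treat one set $C_T$. The map $z=\sigma+t\phi$ sends it to an affine space of dimension $2N$, on which $\varpi^N$ is a multiple of Lebesgue measure. The set $C_T$ and this map are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. So the number of isolated points in a fiber is uniformly bounded \cite{vdD}. By the area formula, it is enough to bound the measures of the images of the sets
$$C_{T,m}=\{x\in C_T:\ e^{-m-1}<\lambda(x)\le e^{-m}\}$$
by a summable sequence.

On $C_{T,m}$ we have $|z_e|=O(m)$, and the $\lambda_e$ have a gap with $\eps\le e^{-m/|T|}$. By Lemma 3.2(i), for one of finitely many pairs $(K,k)$,
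$$\sum_{e\subset K}z_e=\pi t\,(2k-\chi(\dot S))+O(e^{-m/|T|}).$$
If the left-hand side is not constant on the affine space, this is a slab of measure $O(m^{2N}e^{-m/|T|})$, as required.

Suppose that it is constant. Then it equals $\sum a_jL_j(z)$, where $a_j+a_{j'}$ is $1$ on the edges of $K$ and $0$ on the others. On a triangle, the values of the $a_j$ are $(\frac12,\frac12,\frac12)$, $(\frac12,\frac12,-\frac12)$ or $(0,0,0)$. Since $\Sigma$ is connected and $K$ has an edge, the last case does not occur. So every triangle outside $K$ has a side in $K$ and its apex outside $K$. Hence $S$ is principal. For large $m$, Lemma 3.2(iii) then contradicts admissibility.
\end{proof}

\section{The degree of the earthquake map}

By Corollary 3.3, the map $E$ is proper over the complement of the walls. It has a degree $\delta(Z)$ there, which is locally constant in $(\theta,Z)$. We also define
$$\Delta(Z)=\sum_\gamma D_{G(\gamma)}\big(\theta,(\alpha_c(Z))_{c\in\gamma}\big).$$
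The sum is over all multicurves, and it is locally finite.

\begin{thm}
If no $\theta_j$ is an integer and $Z$ lies on no wall, then $\delta(Z)=\varsigma(\theta)\Delta(Z)$.
\end{thm}

We will show that both sides jump in the same way across the walls, and that both vanish somewhere.

\subsection{Crossing a wall}

We call $\theta$ \emph{generic} if $1,\theta_1,\dots,\theta_n$ are linearly independent over $\mathbb Q$. Fix a generic $\theta$ and a nonempty wall $W=\{A_{S,k}=0\}$ of $\cT=\cT(2\pi t\theta)$. The multicurve $\gamma=(c_1,\dots,c_r)$ associated with $S$ is nonempty. In Fenchel--Nielsen coordinates adapted to $\gamma$, the wall is a hyperplane.

Let $\cT'$ be the space of hyperbolic structures on the cut surface with equal lengths on the two sides of each $c_a$. Let $\cS'$ be the space of spherical structures on it with equal angles. The lengths and angles at the $p_j$ remain fixed. Cutting defines a principal $\R^r$-bundle $\Pi:\cT\to\cT'$.

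The earthquake maps of the components define $E':\cS'\to\cT'$. We orient both spaces by the forms of the components and by the $d\alpha_{c_a}$. The degree of $E'$ is then the product $\delta'=\prod_v\delta_v$. The cluster $S$ is principal in $\Sigma_0$. It defines a wall $W'$ of $\cT'$, and $W=\Pi^{-1}(W')$.

We say that $Z\in W$ is \emph{simple} if $\alpha_{c_a}(Z)\notin\Z$ for all $a$, and if $A_{S,k}$ is the only wall function vanishing at $Z$ and the only one vanishing at $\Pi(Z)$.

\begin{lem}
The points of $W$ that are not simple lie in a locally finite union of proper analytic subsets of $W$.
\end{lem}

\begin{proof}
Each $\alpha_{c_a}$ is either nonconstant or irrational on $W$. Let $A$ be a wall function of $\cT$ or of $\cT'$ that vanishes identically on $W$. None of its curves crosses $\gamma$, since twisting would make $A$ unbounded. None of them is a nonperipheral curve of some $\Sigma_v$, since its length could be changed freely.

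So $A$ is an affine function of the $\alpha_{c_a}$ with integer slopes, and $A=qA_{S,k}$ for some $q\in\mathbb Q$. Both constant terms are signed sums of some of the $\theta_j$, minus a positive integer. Genericity gives $q>0$, and then $q=1$. The coefficients of $A$ now determine the cluster and the integer $k$.
\end{proof}

The \emph{jump} of a function at a point of a wall is its value on the side $A_{S,k}>0$ minus its value on the other side.

\begin{prop}
If $Z_0\in W$ is simple, the jump of $\delta$ at $Z_0$ equals the jump of $\delta'$ at $\Pi(Z_0)$.
\end{prop}

\begin{proof}
We use the following description of a jump. Let $(A,h):M\to(-a,a)\times H$ be a continuous map between oriented manifolds of the same dimension. Let $\mu:M\to[0,\infty)$ be continuous. Suppose that $(A,h,\mu)$ is proper and that $A\to0$ as $\mu\to\infty$. Over a fixed value of $h$, the pair $(A,\mu)$ defines a locally finite $1$-cycle in a strip. Its intersection number with the boundary of a tall rectangle is zero. Hence the jump of the degree across $A=0$ equals the degree of $(\mu,h)$ over large values of $\mu$, up to a universal sign.

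Choose a small box $B'$ around $\Pi(Z_0)$, with coordinates $(A,h)$ where $A=A_{S,k}$. Choose a smaller box $B$ around $Z_0$, with coordinates $(A,h,u)$ where $u$ is the twist, such that $\Pi(\overline B)\subset B'$. Their closures meet no other wall and contain no point where some $\alpha_{c_a}$ is an integer. We prove two statements that match the ends of $\cS(\theta)$ and of $\cS'$.

\smallskip
(a) \emph{Let $x'_\nu\in\cS'$ satisfy $\lambda(x'_\nu)\to0$ and $E'(x'_\nu)\to Z'\in\overline{B'}$. Then $x'_\nu$ can be glued for large $\nu$. For any choice of twists, the glued surfaces satisfy $\Pi E(x_\nu)\to Z'$ and $\lambda(x_\nu)\to0$.}

We may pass to subsequences. By Corollary 3.3, the components other than $\Sigma_0$ converge to spherical surfaces $P_v$. By Lemma 3.4, the component $\Sigma_0$ converges to a grafted surface $P_0$.

Fix disjoint small circles around the new punctures of $P_0$, each invariant under the local monodromy. They are limits of round curves of $x'_\nu$, which bound conical discs by Lemma 2.6. These punctures develop to $\infty$ and the scaling factors tend to infinity, so the radii of the discs tend to $\pi$. On the other components, the new singularities are centers of conical discs of a fixed radius. So gluing is possible.

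The radii of the removed discs can be chosen so that, for large $\nu$, any given compact subset of each $P_v$ remains in $x_\nu$. Thus $x_\nu$ converges to $P_v$, just as $x'_\nu$ does. Lemma 2.5 gives $\Pi E(x_\nu)\to Z'$. A fixed nonperipheral loop of $P_0$ that avoids the poles of the developing map has spherical length tending to $0$. By compactness, this forces $\lambda(x_\nu)\to0$.

\smallskip
(b) \emph{Let $x_\nu\in\cS(\theta)$ satisfy $\lambda(x_\nu)\to0$ and $E(x_\nu)\to Z\in\overline B$. Then for large $\nu$, the surface $x_\nu$ is glued from some $x'_\nu$, with $E'(x'_\nu)\to\Pi(Z)$ and $\lambda(x'_\nu)\to0$.}

By Lemma 3.4, we may assume that $x_\nu$ converges to grafted surfaces $P_v$. The monodromy of $x_\nu$ along $c_a$ is a rotation that converges to a nontrivial elliptic element. So the invariant circles around the new punctures of the $P_v$ are limits of round curves of $x_\nu$. Cut along disjoint ones to obtain $x'_\nu$. By Lemma 2.6, the cuts can be moved arbitrarily deep into the ends of $P_v$. Hence $x'_\nu$ also converges to the $P_v$, and we conclude as in (a).

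\smallskip
Put $\mu'=1/\lambda$ on $\cS'$. For large $R$, let $U'=\{E'\in B',\ \mu'>R\}$, and let $U\subset\cS(\theta)$ be the set of surfaces glued from $U'$. It is a principal $\R^r$-bundle over $U'$. On $E^{-1}(B)$, define $\mu=\mu'$ on $U$ and $\mu=R$ elsewhere. By (a), the frontier of $U$ in $E^{-1}(B)$ has $\mu'=R$, so $\mu$ is continuous. By (b) and Corollary 3.3, the map $(E,\mu)$ is proper. By (a), we have $A\circ E\to0$ as $\mu\to\infty$.

The jump of $\delta'$ is therefore the degree of $(\mu',h\circ E')$ on $U'$. The jump of $\delta$ is the degree of $(\mu,h\circ E,u\circ E)$ on $U$. By (a), the maps $h\circ E$ and $h\circ E'$ are uniformly close for large $\mu$, so we can replace the first by the second. The resulting map on $U$ covers the map on $U'$. On each fiber it is a map $\R^r\to\R^r$ commuting with integer translations, because $E$ commutes with Dehn twists. Such a map has degree $1$.

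It remains to compare orientations. On the hyperbolic side, each curve contributes $4\pi^2t^2\alpha\,d\alpha\wedge du$ to (2.1). On the spherical side, where $\omega=-\varpi$, it contributes $4\pi^2\alpha\,d\alpha\wedge du$. The two bundles are thus oriented in the same way, and the degrees are equal.
\end{proof}

\begin{lem}
Let $\theta$ be generic and $N\ge1$. If all the curves of a given pants decomposition are short enough on $Z$, then $Z$ lies on no wall and $\delta(Z)=0$.
\end{lem}

\begin{proof}
By the collar lemma, a simple curve of bounded length is then peripheral or is one of the pants curves. So a wall function that is close to $0$ at $Z$ makes a nontrivial signed sum of the $\theta_j$ close to an integer. This is impossible. Thus $Z$ is on no wall. By Lemma 3.2(iii), $\lambda$ is bounded below on the preimages of all such $Z$. The images of surfaces with $\lambda$ bounded below stay in a compact subset of moduli space. Hence $Z$ has no preimage when the curves are short enough.
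\end{proof}

\subsection{The function $\Delta$}

We write $[\,\cdot\,]$ for indicator functions. We integrate them against the compactly supported Euler characteristic $d\chi$, which is linear and satisfies Fubini's theorem \cite{vdD}. The integral of a nonempty closed polyhedron depends only on its recession cone. It is $1$ if the polyhedron is bounded, and $0$ if it is unbounded and contains no line.

Attach a variable $s_j$ to each leg and a variable $s_h$ to each half-edge of $G$. Let $s(v)$ be the sum of all the variables at $v$. For an edge $e=\{h,h'\}$, put
$$H_e=[s_h+s_{h'}\ge0],\qquad Q_e=H_e\,[s_h<\alpha_e]\,[s_{h'}<\alpha_e].$$
With $b_v(k)=(-1)^{g_v}\binom{m_v+k-1}{k}$, we have
\begin{equation}
D_G=\sum_{(k_v)}\prod_vb_v(k_v)\int\prod_j[-\theta_j\le s_j<\theta_j]\prod_e(Q_e-H_e)\prod_v[s(v)\le-m_v-2k_v]\,d\chi .
\end{equation}
Indeed, $\int[-\theta\le s<\theta][s\le y]\,d\chi=[-\theta\le y]-[\theta\le y]$, which produces the signs $\epsilon_j$. Next,
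\begin{equation}
Q_e-H_e=H_e\big(-[s_h\ge\alpha_e]-[s_{h'}\ge\alpha_e]+[s_h\ge\alpha_e][s_{h'}\ge\alpha_e]\big),
\end{equation}
which produces the sets $O$. The recession cone of the polyhedron in Definition 1.2 consists of the nonnegative circulations on the directed edges. It is zero if there is no directed cycle. Otherwise it is nonzero and contains no line, so the term vanishes.

\begin{prop}
The function $\Delta$ is locally constant in $(\theta,Z)$ outside the walls. If $\theta$ is generic, then:
\begin{itemize}
\item[(i)] its jump at a simple point $Z_0\in W$ equals the jump of $\prod_v\Delta_v$ at $\Pi(Z_0)$;
\item[(ii)] if $N\ge1$, it vanishes when all the curves of a given pants decomposition are short enough.
\end{itemize}
\end{prop}

\begin{proof}
Expand (4.1) using (4.2) and
$$[-\theta_j\le s_j<\theta_j]=[s_j\ge-\theta_j]-[s_j\ge\theta_j].$$
Each term is the integral of a closed polyhedron. It is a constant when this polyhedron is nonempty, and zero otherwise.

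By Farkas' lemma, emptiness is decided by the nonnegative combinations of the defining inequalities in which all variables cancel. Such a combination has a weight $y_v$ at each vertex and a weight at most $\min(y_v,y_{v'})$ on each inequality $H_e$ for an edge $vv'$. The remaining weight at each half-edge or leg falls on its lower bound. Decomposing by level sets and by connected components, we may assume that all weights are $0$ or $1$ and that the support is connected.

The chosen vertices, glued along the chosen edges, then form a subsurface. Remove from it a disc around each leg for which the inequality $s_j\ge\theta_j$ is used. If no marked point remains, the resulting inequality is always strictly false. Otherwise we get a cluster $S$, and the inequality is $A_{S,k}\ge0$, where $k$ is the sum of the $k_v$ over the chosen vertices. This proves local constancy.

(i) Only the terms that contain the inequalities corresponding to $(S,k)$ can jump at $Z_0$. They come from the multicurves containing $\gamma$, and these correspond bijectively to the multicurves of the cut surface. Such a term is zero for $A_{S,k}<0$. Its jump is its value at $Z_0$, where all these inequalities hold with equality on the polyhedron. The same description applies to $\prod_v\Delta_v$. The two expressions differ only in the factors attached to the edges $e=\{h,h'\}$ of $\gamma$, which become pairs of legs.

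Suppose that only $h$ is on the side of $S$. The terms of (4.2) that contain $[s_h\ge\alpha_e]$ add up to $-[s_h\ge\alpha_e]\,H_e\,[s_{h'}<\alpha_e]$. On the set $s_h=\alpha_e$, this equals
$$-[s_h\ge\alpha_e]\cdot[-\alpha_e\le s_{h'}<\alpha_e].$$
This is the relevant term of the leg $h$, times the full factor of the leg $h'$.

Suppose that both halves are on the side of $S$. The relevant term is $H_e[s_h\ge\alpha_e][s_{h'}\ge\alpha_e]$, in which $H_e$ is redundant. It is the product of the relevant terms of the two legs. So the jumps agree.

(ii) Curves that cross the pants curves are long. Hence only the subsets of the pants decomposition contribute to $\Delta$.

We claim that replacing $Q_e-H_e$ by $H_e$ in (4.1) amounts to contracting $e$. If $e$ joins distinct vertices, this follows from
$$\int H_e\,[s_h\le y][s_{h'}\le y']\,d\chi=[y+y'\ge0]$$
and from Vandermonde's identity for the $b_v$. If $e$ is a loop, it follows from
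$$\int H_e\,[s_h+s_{h'}\le y]\,d\chi=-[y\ge0],$$
where the sign accounts for the increase of $g_v$.

Summing over all subsets, $\Delta$ is therefore given by (4.1) for the pants graph, with $Q_e$ in place of $Q_e-H_e$. After integrating over the legs, each vertex factor is a combination of functions $[\sum s_h\le y]$, where $y$ ranges over a discrete set that does not contain $0$. When the $\alpha_e$ are small, these functions are constant on the support of $\prod Q_e$. Finally, $Q_e$ is a closed triangle minus two closed sides, so $\int Q_e\,d\chi=0$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem 4.1]
We argue by induction on $N$. If $N=0$, then $\Sigma$ is a sphere with three points. By \cite{UY,E}, the set $\cS(\theta)$ is a single point if
$$\cos^2\pi\theta_1+\cos^2\pi\theta_2+\cos^2\pi\theta_3+2\cos\pi\theta_1\cos\pi\theta_2\cos\pi\theta_3<1,$$
and it is empty otherwise. Let $q(y)$ be the integer nearest to $y/2$. Pairing opposite sign vectors gives
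$$\Delta=q(\theta_1+\theta_2+\theta_3)-q(\theta_1+\theta_2-\theta_3)-q(\theta_1-\theta_2+\theta_3)+q(\theta_1-\theta_2-\theta_3).$$
Both $\Delta$ and $\varsigma\delta$ extend to odd, $2$-periodic functions of each $\theta_j$. On $(0,1)^3$, both are the indicator of the region where $\sum\theta_j>1$ and $\sum\theta_j-2\theta_l<1$ for all $l$. So they are equal.

Let $N\ge1$ and let $\theta$ be generic. The components of any cut surface have smaller $N$. Their signs satisfy $\prod_v\varsigma_v=\varsigma(\theta)$, because each new angle appears twice. By induction and Propositions 4.3 and 4.5, the function $\delta-\varsigma\Delta$ has no jump at simple points. By Lemma 4.2, the remaining points of the walls have codimension at least two. So this function is constant, and it is zero by Lemma 4.4 and Proposition 4.5(ii).

For any other $\theta$, the equality follows because both sides are locally constant in $(\theta,Z)$.
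\end{proof}

\begin{proof}[Proof of Theorem 1.3]
The form $E_t^*\varpi^N$ is a polynomial in $t$. By Proposition 3.5, it is absolutely integrable for every $t>0$. By interpolation, so are its coefficients. Hence
$$I(t)=\int_{\MS_{g,n}(\theta)}\frac{E_t^*\varpi^N}{N!}$$
is a polynomial in $t\in\C$. Since $E_i^*\varpi=-\omega$, the volume is finite and equals $(-1)^NI(i)$.

Let $t>0$. The walls have measure zero, because $\theta$ is admissible. The map $E_t$ is continuous and piecewise analytic. So at almost every $Z$, the degree $\delta(Z)$ is the number of preimages counted with the sign of the Jacobian. By the change of variables formula, $I(t)$ is the Weil--Petersson integral of $\delta=\varsigma\Delta$ over the moduli space of hyperbolic surfaces with boundary lengths $L=2\pi t\theta$.

We apply Mirzakhani's integration formula \cite{Mi}, in the form given in \cite{ABO}. For a bounded function $f$ with bounded support that is invariant under $\Aut G$, the integral of $\sum_{\gamma\text{ of type }G}f(\ell_\gamma)$ over this moduli space is
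$$\frac1{|\Aut G|}\int f(\ell)\prod_vV_{g_v,n_v}(L_v,\ell_v)\prod_e\ell_e\,d\ell_e .$$
With $\ell_e=2\pi t\alpha_e$, we obtain
$$I(t)=\varsigma(\theta)\sum_G\frac{(2\pi t)^{2|E(G)|}}{|\Aut G|}\int D_G(\theta,\alpha)\prod_vV_{g_v,n_v}(2\pi t\theta_v,2\pi t\alpha_v)\prod_e\alpha_e\,d\alpha_e .$$
Both sides are polynomials in $t$, so the identity also holds at $t=i$.
\end{proof}

\section{Examples}

\begin{ex}
Let $(g,n)=(1,1)$ and $2m-1<\theta<2m+1$. The graph without edges has $D_G=-m$. The graph with one loop has two automorphisms, and $D_G=\sum_{k=0}^{m-1}[2\alpha\le\theta-1-2k]$. Theorem 1.3 gives
$$\Vol\MS_{1,1}(\theta)=\varsigma(\theta)\frac{\pi^2}{12}\Big(m(1-\theta^2)+3\sum_{k=0}^{m-1}(\theta-1-2k)^2\Big)=\frac{\pi^2}6\,m(\theta-m)|\theta-2m| .$$
It tends to $0$ at even angles, where the monodromy becomes rigid \cite{EMP}.
\end{ex}

\begin{ex}
Let $(g,n)=(0,4)$, with all $\theta_j<1$ and $0<\sum\theta_j-2<2\min\theta_j$. This is the range studied by Luo and Tian \cite{LT}. Only positive signs and $k_v=0$ are feasible. For the graph of a splitting $ab|cd$, we get $D_G=-[\alpha\le\beta_{ab|cd}]$, where $\beta_{ab|cd}=\max(\theta_a+\theta_b,\theta_c+\theta_d)-1$. Hence
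$$\Vol\MS_{0,4}(\theta)=2\pi^2\Big(\sum_j\theta_j^2-1-\beta_{12|34}^2-\beta_{13|24}^2-\beta_{14|23}^2\Big).$$
\end{ex}

\begin{ex}
Take five equal angles with $3/5<\theta<1$ on the sphere, and put $\beta=2\theta-1$. The ten graphs with one edge have $D_G=-[\alpha\le\beta]$. The fifteen graphs with two edges have $D_G=[\alpha_1\le\beta][\alpha_2\le\beta]$. The sum is
$$\Vol\MS_{0,5}(\theta,\dots,\theta)=10\pi^4(3\theta^2-1-2\beta^2)^2=10\pi^4(5\theta-3)^2(1-\theta)^2 .$$
It vanishes at both ends of the interval, where the area tends to zero and where the singularities disappear. The separate terms of Theorem 1.3 do not have this property.
\end{ex}

Our result does not cover the angles that violate the non-bubbling condition, where the proof of Proposition 3.5 breaks down. It also leaves a natural question. Do the spherical volumes satisfy a closed recursion, as Mirzakhani's polynomials do?

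\end{document}
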